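# The Optimal Load of Parallel Joins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the worst-case load of every join query in the massively parallel computation (MPC) model. With relations of size $N$ and $p$ machines, where $N$ is at least a sufficiently large polynomial in $p$, the optimal constant-round load is $\Theta(N/p^{1/\kappa})$. Here $\kappa$ is the reduced quasi vertex-cover number of Frisk, Fan and Koutris, who proved an upper bound of $\tilde O(N/p^{1/\kappa})$ and left its optimality open. Our algorithm is deterministic and has no logarithmic overhead. It extends the sparsity-aware partitioning of Censor-Hillel, Leitersdorf and Turner. Our lower bound holds for randomized algorithms with arbitrary messages, and its hard instances are built from flags of subspaces.

## 1. Introduction

### The problem

A join query is a hypergraph $H=(V,E)$ with $V=[k]$ and $|E|=m$. Edges are nonempty, and every vertex (attribute) lies in an edge. An instance $R$ has, for each $e\in E$, a relation $R_e$ of at most $N$ tuples over the attributes $e$. Each value occupies a word of $\Theta(\log N)$ bits. The task is to list
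$$\operatorname{Join}(R)=\{x : x_e\in R_e\text{ for all }e\in E\}.$$
The query is fixed, and implicit constants may depend on it.

In the MPC model [3], the input tuples start evenly distributed over $p$ machines. The machines compute and exchange messages in synchronous rounds, and the union of their outputs must be $\operatorname{Join}(R)$. The *load* is the largest number of words that a machine starts with or receives in one round. The central question is the optimal load in a constant number of rounds when $N\gg p$.

For nonempty $S\subseteq V$, let $H_S$ be the hypergraph on $S$ whose edges are the inclusion-maximal sets among the traces $e\cap S$. Let $\tau^*$ denote the fractional vertex cover number. By duality it equals the largest total weight of a *fractional edge packing*, which is a vector $u\ge0$ with $\sum_{e\ni v}u_e\le1$ for all $v$. Following [9], define
$$\kappa=\max_{\emptyset\ne S\subseteq V}\tau^*(H_S).$$
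Then $1\le\kappa\le k$. Moreover, $\kappa$ is at least the fractional edge cover number $\rho^*$, and the ratio $\kappa/\rho^*$ is unbounded over queries [9].

### Previous results

**Upper bounds.** Load $\tilde O(N/p^{1/\rho^*})$ is achievable for binary relations [14] and for acyclic queries [12, 13]. Algorithms for arbitrary queries were given by Koutris, Beame and Suciu [15], Qiao and Tao [16], and Aamer and Ketsman [2]. The best general bound is $\tilde O(N/p^{1/\kappa})$, attained by the hash-based algorithm of Frisk, Fan and Koutris [9].

**Lower bounds.** The known general lower bound is $\Omega(N/p^{1/\rho^*})$ bits [15]. Stronger bounds are known for special queries. Hu [12] and Hu and Tao [13] showed that $\rho^*$ is not the right exponent for certain cyclic queries, for algorithms that treat tuples as indivisible. Aamer, Hu and Ketsman [1] settled further classes in which every attribute lies in two relations. Frisk, Fan and Koutris suggested that $\kappa$ is the right exponent for every query, and left this open.

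### New results

**Theorem 1.** Fix $\varepsilon>0$. If $N\ge p^{1/\kappa+\varepsilon}$, the join can be computed deterministically in $O(1)$ rounds with load $O(N/p^{1/\kappa})$. The constants depend only on $H$ and $\varepsilon$.

The *view* of a machine is its initial input together with everything it receives, encoded as a bit string. A machine's output is a function of its index, its view, and the random coins, which may be shared.

**Theorem 2.** For every $H$ there are constants $c,C>0$ with the following property. Let $N\ge Cp^{4096k^2m^3}$. There is a distribution on instances with relations of size at most $N$ on which every algorithm whose views have at most
$$c\,\frac{N\log N}{p^{1/\kappa}}$$
bits is correct with probability at most $1/10$.

An $r$-round algorithm with load $L$ has views of $O(rL\log N)$ bits, so Theorem 2 gives $rL=\Omega(N/p^{1/\kappa})$.

**Corollary.** For every join query, in the range of Theorem 2, the optimal constant-round load is $\Theta(N/p^{1/\kappa})$ words, both for deterministic and for bounded-error randomized algorithms.

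This answers the main question of [9]. We make no claim of optimality below the stated threshold on $N$, whose exponent we have not optimized.

### Methods and credit

The algorithm starts from the key idea of Censor-Hillel, Leitersdorf and Turner [6], later developed into partition trees [5]. They cut the matrix multiplication cube one coordinate at a time. The next coordinate is partitioned separately inside each existing part, using counts of nonzero entries, so that communication is balanced deterministically.

We apply this step repeatedly to all attributes. From [9] we take the use of guards, and the idea of changing the vertex cover when an attribute becomes heavy. The new ingredient is a volume that no split increases. It allows logarithmically many splits with only a constant total loss.

The lower bound shows that no way of dividing the work does better. If attributes are independent, Finner's inequality [8] limits the fraction of the output that one machine can produce. However, independent attributes usually cannot give all relations the same size. For example, if the edges are the rows and columns of a $2\times3$ grid, equal sizes $N$ would force the product space to have both $N^2$ and $N^3$ points.

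We therefore use flags of subspaces. The members of a flag share almost all of their entropy, which lets us equalize the sizes, yet they look independent to bounded test functions. That high-dimensional expanders behave like product spaces is a known theme; see Gur, Lifshitz and Liu [11]. We also use a standard box-norm argument (as in [7]) and a counting argument over views in the spirit of [15].

## 2. A partition lemma

In this section relations may be multisets, and all domains are finite.

A *cell* is a pair $(B,S)$, where $B=\prod_{v\in V}B_v$ is a nonempty box, $S\subseteq V$, and $B_v$ is a singleton for each $v\notin S$. Attributes outside $S$ are called *fixed*. Let $R_e[B]$ consist of the tuples of $R_e$ in $\prod_{v\in e}B_v$.

The cell is *$n$-guarded* if every edge $e$ meeting $S$ has a *guard*: an edge $g$ with $e\cap S\subseteq g$ and $|R_g[B]|\le n$.

Put $\Delta=8m$ and $C_0=m^k(2\Delta^k)^\kappa$.

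**Lemma 3.** Let $L>0$ and $t\ge1$. Every $tL$-guarded cell $(B,S)$ can be partitioned into at most $C_0^{|S|}t^\kappa$ cells that are $L$-guarded. Whenever an attribute $v\in S$ is fixed to a value $a$ in one of these cells, some relation has at least $2L/\Delta$ tuples with $v$-value $a$.

*Proof.* We use induction on $|S|$. If $S=\emptyset$, the cell is already $L$-guarded.

Otherwise, choose one guard of size at most $tL$ for each edge of $H_S$, and let $F$ be the set of chosen guards. By maximality, their traces on $S$ are exactly the edges of $H_S$. Let $x\in[0,1]^S$ be an optimal fractional vertex cover of $H_S$, so that
$$\sum_{v\in S}x_v\le\kappa,\qquad \sum_{v\in e\cap S}x_v\ge1\quad(e\in F).$$

We maintain a scale $n$ and a collection of *active* boxes. Each active box $B$ has budgets $b_{v,e}\ge0$, for $e\in F$ and $v\in e\cap S$. Its *width* at $v$ is $b_v=\sum_e b_{v,e}$, and its *volume* is $\prod_{v\in S}b_v$. The invariants are
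$$1\le b_v\le\Delta,\qquad |R_e[B]|\le\max\Big\{L,\ n\prod_{v\in e\cap S}b_{v,e}\Big\}\quad(e\in F).\tag{1}$$
Initially the given box is active, $n=tL$, and all budgets equal 1.

**Splitting an active box $B$ along $v$.** For $a\in B_v$ and $e\in F$ containing $v$, set
$$w_e(a)=b_{v,e}\,\frac{|\{r\in R_e[B]:r_v=a\}|}{|R_e[B]|}$$
if $|R_e[B]|>L$, and set $w_e(a)=0$ otherwise. The weights $w(a)=\sum_e w_e(a)$ sum to at most $b_v$. Call $a$ *heavy* if $w(a)\ge2$, and *light* otherwise.

Each heavy value $a$ gives a *retired* child, in which $v$ is fixed to $a$. For accounting, this child has width 1 at $v$ and inherits the other widths. Since $w(a)\ge2$ and $b_v\le\Delta$, some relation has at least $2L/\Delta$ tuples with $v$-value $a$.

If the light values have total weight at least 1, divide them into groups of weight in $[1,4)$. To do so, close a group as soon as its weight reaches 1, and merge any remainder into the last group. If their total weight is below 1, put them in a single group, omitted if empty.

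Each group $G$ gives an active child with $B_v=G$ and new budgets $b_{v,e}=\sum_{a\in G}w_e(a)$. If the resulting width is below 1, raise one of these budgets to make it 1. All other budgets are inherited.

The active children satisfy (1). Indeed, a relation of size at most $L$ remains so, and a relation not containing $v$ is unchanged. For any other relation, the size and the budget at $v$ are multiplied by the same factor, before any raising.

The widths of all children at $v$ sum to at most the parent's width $b_v$. This is clear when the light weight is at least 1. Otherwise, if there are $h$ heavy values, the sum is at most $h+1\le\max\{1,2h\}\le b_v$. Thus **a split does not increase the total volume**. Also, every child has volume at least 1.

**Stages.** Run $J=\lceil\log_2(t\Delta^k)\rceil$ stages, each consisting of two steps.

1. Halve $n$, and multiply each budget $b_{v,e}$ of each active box by $2^{x_v}$.
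2. For each $v\in S$ in turn, split all active boxes along $v$.

Widths are at most $\max\{m,4\}\le\Delta/2$ at the start of a stage. Since $x$ is a vertex cover with entries at most 1, step 1 preserves (1). It multiplies each volume by at most $2^\kappa$.

Let $W_j$ be the total active volume after stage $j$, and let $r_j$ be the number of boxes retired during that stage. Then $W_0\le m^k$ and $W_j+r_j\le2^\kappa W_{j-1}$. Hence
$$W_J+\sum_{j=1}^J r_j2^{\kappa(J-j)}\le m^k2^{\kappa J}\le C_0t^\kappa.\tag{2}$$

After the halving in stage $j$ we have $n\Delta^k\le2^{J-j}L$. So by (1), every box created in that stage has at most $2^{J-j}L$ tuples in each relation of $F$.

The final active boxes therefore form $L$-guarded cells, and there are at most $W_J$ of them. A box retired along $v$ in stage $j$, paired with $S\setminus\{v\}$, is a $2^{J-j}L$-guarded cell. By induction it splits into at most $C_0^{|S|-1}2^{\kappa(J-j)}$ cells of the required kind. Summing and applying (2) proves the lemma. ∎

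## 3. The algorithm: proof of Theorem 1

The stages of Lemma 3 need no communication, because we run them locally on a small table of counts.

Let $\Lambda=N/p^{1/\kappa}\ge p^\varepsilon$. Goodrich [10] showed that $n$ records can be sorted deterministically on $p$ machines with load $O(n/p)$ in $O(\log n/\log(n/p+1))$ rounds. Thus $O(p\Lambda)$ records can be sorted in $O(1)$ rounds with load $O(\Lambda)$. Segmented prefix sums and broadcasts have the same cost, using a tree of fan-out $\Theta(\Lambda)$.

These primitives let us count records by key, remove duplicates, and look up a record by key. They also let us replace each record by a prescribed number of numbered copies, provided the total is $O(p\Lambda)$. For this, prefix sums assign each record an interval of positions, and each position finds its record by sorting and broadcasting.

Set $h=\lceil2k/\varepsilon\rceil$ and $t=p^{1/(\kappa h)}$, so that $t^{2k}\le\Lambda$. We run $h$ phases and maintain the following invariant.

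> After phase $i$ there are $O(t^{\kappa i})$ subinstances. Their relations have size at most $N/t^i$, and their joins partition $\operatorname{Join}(R)$.

Since $\kappa\ge1$, there are always $O(p)$ subinstances and $O(Nt^{(\kappa-1)h})=O(p\Lambda)$ tuples. Discard subinstances with an empty relation. Assign each remaining subinstance a coordinator, with $O(1)$ subinstances per machine.

A phase processes all subinstances in parallel. Consider one whose relations have size at most $tL$, where $L\ge\Lambda\ge1$ is the next size bound.

**Step 1: form buckets.** For each attribute $v$, let $d(a)$ be the number of tuples with $v$-value $a$, summed over all relations containing $v$. Put $\theta=L/\Delta$.

Each value with $d(a)\ge\theta$ forms its own bucket. Order the other values, and put $a$ in the bucket numbered $\lfloor\sum_{a'<a}d(a')/\theta\rfloor$, where the sum ranges over these other values. Each bucket of this second kind has total degree below $2\theta$. Since $\sum_a d(a)\le mtL$, there are $O(t)$ buckets per attribute.

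**Step 2: partition locally.** For each relation, count the tuples having each vector of buckets. Send these $O(t^k)$ counts, and the values of the singleton buckets, to the coordinator.

The counts describe a multiset instance whose values are buckets. The coordinator applies Lemma 3 to its full box, with $S=V$, and obtains $O(t^\kappa)$ cells. A fixed bucket has degree at least $2\theta$, so it consists of one original value. The cells are therefore $L$-guarded cells of the subinstance itself.

**Step 3: distribute the guards.** For each cell, the coordinator records the set $S$, the fixed values, and a choice of guards. It also lists all triples consisting of a cell, one of its guards, and a bucket vector of that guard inside the cell. This takes $O(t^{\kappa+k})=O(\Lambda)$ records.

Using counting, copying and lookup, make one copy of each tuple for every triple that matches it. Each cell receives at most $mL$ tuples, so the total over all subinstances is $O(p\Lambda)$.

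**Step 4: form the new relations.** Consider a cell $(B,S)$ and an edge $e$ with guard $g$. Each tuple of $R_g[B]$ determines a candidate tuple over $e$: use its values on $e\cap S$, and the fixed values on $e\setminus S$. If $e\cap S=\emptyset$, the fixed values give a single candidate.

Look up the candidates in $R_e$, and let $R_e^B$ be the set of those present. Then $|R_e^B|\le L$. Moreover, $R_e^B\subseteq R_e[B]$, and $R_e^B$ contains $x_e$ for every join result $x\in B$. So the join of the new relations is exactly the part of the old join inside $B$. This restores the invariant.

Each phase takes $O(1)$ rounds with load $O(\Lambda)$. After $h=O(1)$ phases there are $O(p)$ subinstances of size $O(\Lambda)$. Send $O(1)$ of them to each machine and solve them locally. ∎

## 4. The lower bound: proof of Theorem 2

Until the last part of Section 4.4, assume that **no edge of $H$ contains another**. We first prove the theorem with $\tau=\tau^*(H)\ge1$ in place of $\kappa$.

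### 4.1 An approximate Finner inequality

Let $X=(X_1,\dots,X_k)$ be a random vector with finite range. Write $X_{-i}$ for all coordinates except the $i$th. Call $X$ *$\lambda$-mixing* if, for every $i$ and all $[-1,1]$-valued functions $\phi=\phi(X_{\le i})$ and $\psi=\psi(X_{-i})$,
$$\big|\mathbb E\big[\phi\cdot(\psi-\mathbb E[\psi\mid X_{<i}])\big]\big|\le\lambda.$$
Informally, given the past, $X_i$ looks independent of the future. Vectors with independent coordinates are 0-mixing. Inserting constant coordinates preserves $\lambda$-mixing.

**Lemma 4.** Let $X$ be $\lambda$-mixing and let $0<\delta\le1$. If $\Pr[X_e\in A_e]\le\delta$ for every $e\in E$, then
$$\Pr[X_e\in A_e\text{ for all }e]\le(2\delta)^\tau+km2^m\lambda/\delta.$$

*Proof.* Let $u$ be a fractional edge packing of total weight $\tau$. Define
$$Z_{e,i}=\delta+\Pr[X_e\in A_e\mid X_{\le i}],\qquad \Phi_i=\prod_e Z_{e,i}^{u_e}.$$
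The probability in question is at most $\mathbb E\Phi_k$, and $\Phi_0\le(2\delta)^\tau$.

If $i\notin e$, then $\mathbb E|Z_{e,i}-Z_{e,i-1}|\le\lambda$. This follows from mixing, with $\psi=\mathbf 1[X_e\in A_e]$ and $\phi$ the sign of the difference. On $[\delta,2]^E$, each partial derivative of $\prod_e z_e^{u_e}$ lies in $[0,2^m/\delta]$. Therefore
$$\mathbb E\Phi_i\le\mathbb E\Big[\prod_{e\not\ni i}Z_{e,i-1}^{u_e}\prod_{e\ni i}Z_{e,i}^{u_e}\Big]+m2^m\lambda/\delta.$$

Since $\sum_{e\ni i}u_e\le1$, Hölder's inequality conditional on $X_{<i}$ bounds the expectation on the right by $\mathbb E\Phi_{i-1}$. Summing over $i$ completes the proof. ∎

**Lemma 5.** If $X$ and $Y$ are independent, and are $\lambda$-mixing and $\lambda'$-mixing respectively, then $((X_i,Y_i))_{i\in[k]}$ is $(\lambda+\lambda')$-mixing.

*Proof.* Given test functions $\phi,\psi$ at index $i$, put $\psi_1=\mathbb E[\psi\mid X_{<i},Y]$ and $\psi_2=\mathbb E[\psi\mid X_{<i},Y_{<i}]$. Conditioning on $Y$ gives $|\mathbb E[\phi(\psi-\psi_1)]|\le\lambda$.

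By independence, $\psi_1$ depends only on $X_{<i}$ and $Y_{-i}$, and $\psi_2=\mathbb E[\psi_1\mid X,Y_{<i}]$. Conditioning on $X$ therefore gives $|\mathbb E[\phi(\psi_1-\psi_2)]|\le\lambda'$. ∎

### 4.2 Mixing vectors with projections of equal size

Fix
$$d=16km,\qquad \alpha=\frac1{4md^2}=\frac1{1024k^2m^3}.$$

**Lemma 6.** Let $q$ be a prime power and let $1\le s\le k$. Let $U_1\subset\dots\subset U_s$ be a uniformly random flag of subspaces of $\mathbb F_q^{2d}$ with $\dim U_j=d+j$.

1. The vector $(U_1,\dots,U_s)$ is $q^{-1/2}$-mixing.
2. For nonempty $I\subseteq[s]$, the projection $U_I$ is uniform on a set of size $\Theta(q^{g(I)})$. Here $g(I)$ does not depend on $q$, and $|g(I)-d^2|\le kd$.

*Proof.* (1) The condition at $i=s$ is trivial. For $i<s$, condition on $U_{<i}$ and pass to the quotient by $U_{i-1}$, where $U_0=0$. Then $(U_i,U_{i+1})$ is a uniform incident pair of subspaces of dimensions $a$ and $a+1$ in some $\mathbb F_q^n$, with $1\le a\le n-2$.

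Given $U_{i+1}$, the later subspaces are independent of $U_i$. We may therefore average over them and assume that $\psi$ depends only on $U_{i+1}$. The absolute covariance of $\phi$ and $\psi$ is then at most the ratio of the second to the first singular value of the inclusion matrix $W$ between the two dimensions.

In this proof write $[j]_q=(q^j-1)/(q-1)$. We have $WW^{\mathsf T}=\Gamma+[n-a]_q\,\mathrm{Id}$, where $\Gamma$ is the adjacency matrix of the Grassmann graph on $a$-subspaces. This graph is connected, and by [4, Theorem 9.3.3] its distinct eigenvalues, in decreasing order, are
$$q^{j+1}[a-j]_q[n-a-j]_q-[j]_q,\qquad 0\le j\le\min(a,n-a).$$
The squared ratio of singular values is therefore
$$\frac{q\,[a]_q\,[n-a-1]_q}{[a+1]_q\,[n-a]_q}\le\frac1q.$$

(2) Uniformity holds because the general linear group acts transitively on flags with given dimensions. The number of $a$-subspaces of $\mathbb F_q^n$ lies between $q^{a(n-a)}$ and $4q^{a(n-a)}$. For $I=\{j_1<\dots<j_r\}$, choosing the subspaces in order gives
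$$g(I)=d^2-j_1^2+\sum_{l=2}^r(j_l-j_{l-1})(d-j_l).$$
Both $j_1^2$ and the sum lie in $[0,kd]$. ∎

**Proposition 7.** For every real $M\ge1$ there is a random vector $X$, with coordinates $X_v=(Y_v,T_v)$, such that:

1. the *tags* $T_v$ are independent, uniform on a set of size $K\ge M^{4\alpha}$, and independent of $Y$;
2. $X$ is $mM^{-\alpha}$-mixing;
3. for each $e\in E$, $X_e$ is uniform on a set $\Omega_e$ of size $\Theta(M)$.

*Proof.* If $m=1$, take $Y$ constant and $K=\lceil M^{1/k}\rceil$. Now let $m\ge2$, and take $K=\lceil M^{1/d}\rceil$.

For each edge $f$, take an independent flag as in Lemma 6, of length $|V\setminus f|$, over a field whose size $q_f$ is chosen below. Assign its subspaces to the vertices of $V\setminus f$ in increasing order. Let $Y_v$ be the list of subspaces assigned to $v$.

The edge $f$ sees nothing of its own flag. Every other edge $e$ sees a nonempty part of that flag, because $e\not\subseteq f$. Hence $X_e$ is uniform on a set of size
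$$\Theta\Big(K^{|e|}\prod_f q_f^{g_{ef}}\Big),\qquad\text{where } g_{ee}=0\text{ and }|g_{ef}-d^2|\le kd\text{ for }e\ne f.\tag{3}$$

We claim that the system
$$\sum_f g_{ef}c_f=1-|e|/d\qquad(e\in E)\tag{4}$$
has a solution with all $c_f\ge2\alpha$.

Let $Q$ be the $m\times m$ matrix with zeros on the diagonal and ones elsewhere, and write $(g_{ef})=d^2(Q+P)$. We use the maximum norm on vectors and its induced matrix norm. Then $\|P\|\le(m-1)k/d\le1/16$. The matrix $Q^{-1}=\mathbf 1\mathbf 1^{\mathsf T}/(m-1)-\mathrm{Id}$ has norm at most 2. So $Q+P$ is invertible, and its inverse has norm at most 4.

Substituting $d^2c=\mathbf 1/(m-1)+z$ turns (4) into
$$(Q+P)z=-P\mathbf 1/(m-1)-(|e|/d)_{e\in E}.$$
The right side has norm at most $2k/d$, so $\|z\|\le8k/d=1/(2m)$. Thus $c_f\ge1/(2md^2)=2\alpha$, as claimed.

Choose $q_f$ to be a power of two in $(M^{c_f},2M^{c_f}]$. Equations (3) and (4) give $|\Omega_e|=\Theta(M)$. By Lemmas 5 and 6, $X$ is mixing with parameter $\sum_f q_f^{-1/2}\le mM^{-\alpha}$. ∎

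### 4.3 Random thinning

To handle arbitrary messages, we make every tuple carry $\Omega(\log M)$ bits of information. Put
$$\sigma=M^{-\alpha/(4m)},\qquad \eta=M^{-\alpha/2}.$$
Form a random instance $R$ by placing each tuple of each $\Omega_e$ in $R_e$ independently with probability $\sigma$.

**Proposition 8.** For sufficiently large $M$, with probability at least $1/2$ the instance $R$ is *good* in the following sense. Every $e$ satisfies $|R_e|\le2\sigma|\Omega_e|$. Moreover, there is an $O(\eta)$-mixing random vector $X'$, supported on $\operatorname{Join}(R)$, such that for every $e$ and every set $A$,
$$\Pr[X'_e\in A]=O\Big(\frac{|A|}{\sigma M}+\eta\Big).\tag{5}$$

*Proof.* We write $\mathbb E$ for expectation over $X$ with $R$ fixed, and $\mathbb E_R$ for expectation over $R$. Define
$$\nu_e=\sigma^{-1}\mathbf 1[X_e\in R_e],\qquad \nu=\prod_e\nu_e,\qquad Z=\mathbb E\nu.$$
At any fixed point, a product of distinct $\nu_e$ has $\mathbb E_R$-mean 1 and lies in $[0,\sigma^{-m}]$. Note that $\sigma^{-m}=M^{\alpha/4}$. We first bound three kinds of error.

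*Total mass.* Take two independent copies of $X$. With probability at least $1-k/K$, their tags differ at every vertex. In that case their values of $\nu$ depend on disjoint sets of sampling decisions. Hence
$$\mathbb E_R(Z-1)^2\le\sigma^{-2m}k/K.$$

*Marginals.* Let $h_e=\mathbb E[\prod_{f\ne e}\nu_f\mid X_e]$ and $\epsilon_e=\mathbb E|h_e-1|$. Take two copies of $X$ that agree on $e$ and are conditionally independent given $X_e$. With probability at least $1-k/K$, their tags differ at every vertex outside $e$. Every $f\ne e$ contains such a vertex, so the two products again use disjoint sampling decisions. Hence
$$\mathbb E_R\,\epsilon_e^2\le\mathbb E_R\,\mathbb E(h_e-1)^2\le\sigma^{-2m}k/K.$$

*Dependence across coordinate $i$.* Let $w_i$ be the product of $\nu_e$ over the edges with $i\in e$ and $\max e>i$. With $Y$ and $T_{<i}$ fixed, write $w_i-1=F(s,t)$, where $s=T_i$ and $t=T_{>i}$. Define $D_i\ge0$ by
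$$D_i^4=\mathbb E_{Y,T_{<i}}\,\mathbb E_{s,s',t,t'}\big[F(s,t)F(s',t)F(s,t')F(s',t')\big],$$
where primes denote independent copies.

With $Y$ and $T_{<i}$ fixed, a function $\phi$ of $X_{\le i}$ depends only on $s$, and a function $\psi$ of $X_{-i}$ depends only on $t$. Two applications of Cauchy–Schwarz, followed by Jensen's inequality, give
$$|\mathbb E[\phi\psi(w_i-1)]|\le\|\phi\|_\infty\|\psi\|_\infty D_i.\tag{6}$$

Suppose that $s\ne s'$ and that $t,t'$ differ in every coordinate. Then the four points have distinct projections on every edge used in $w_i$. As functions of $R$, the four factors are therefore independent with mean zero. It follows that
$$\mathbb E_R D_i^4\le\sigma^{-4m}k/K.$$

Since $K\ge M^{4\alpha}$, each of $|Z-1|$, $\epsilon_e$ and $D_i$ has expectation $O(M^{-3\alpha/4})$. There are constantly many of these quantities. By Markov's inequality, with probability at least $3/4$ they are all $O(M^{-3\alpha/4})$. By Chebyshev's inequality, the bounds on $|R_e|$ fail with probability $O(1/(\sigma M))$.

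Fix an $R$ for which all these bounds hold. For large $M$ we have $Z\ge1/2$. Let $X'$ be $X$ conditioned on lying in $\operatorname{Join}(R)$. Its expectation operator is $\mathbb E'[\,\cdot\,]=\mathbb E[\nu\,\cdot\,]/Z$. Property (5) follows from
$$Z\Pr[X'_e\in A]=\mathbb E\big[\mathbf 1[X_e\in A]\,\nu_eh_e\big]\le\sigma^{-1}\big(|A|/|\Omega_e|+\epsilon_e\big).$$

It remains to prove that $X'$ is mixing. Fix $i$ and test functions $\phi,\psi$, extended by zero where they are undefined. Factor $\nu=\nu^-\nu^+w_i$, where
$$\nu^-=\prod_{\max e\le i}\nu_e,\qquad \nu^+=\prod_{i\notin e,\ \max e>i}\nu_e.$$
Here $\nu^-$ depends only on $X_{\le i}$, and $\nu^+$ depends only on $X_{-i}$. Put
$$\gamma=\frac{\mathbb E[\nu^+\psi\mid X_{<i}]}{\mathbb E[\nu^+\mid X_{<i}]}\in[-1,1],$$
with $\gamma=0$ when the denominator vanishes.

The function $\nu^+(\psi-\gamma)$ has conditional mean zero given $X_{<i}$. Write $w_i=1+(w_i-1)$, and apply the mixing of $X$ to the first term and (6) to the second. This gives
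$$Z\,|\mathbb E'[\phi(\psi-\gamma)]|=\big|\mathbb E[(\nu^-\phi)\,\nu^+(\psi-\gamma)\,w_i]\big|\le2\sigma^{-m}(mM^{-\alpha}+D_i)=O(\eta).$$

The same estimate holds with $\bar\phi=\mathbb E'[\phi\mid X_{<i}]$ in place of $\phi$. Since $\gamma$ depends only on $X_{<i}$,
$$\big|\mathbb E'\big[\phi(\psi-\mathbb E'[\psi\mid X_{<i}])\big]\big|=\big|\mathbb E'[(\phi-\bar\phi)(\psi-\gamma)]\big|=O(\eta).\qquad∎$$

### 4.4 Completing the proof

Choose $M$ so that $\sigma M=c_0N$, where the constant $c_0>0$ is small enough that $2\sigma|\Omega_e|\le N$ for all $e$. Then $\log(1/\sigma)=\Theta(\log N)$ and $\eta=O(N^{-\alpha/2})$. Each attribute has $O(M)\le N^2$ possible values, which we name by words before sampling $R$.

The hard distribution is that of $R$ conditioned on being good. The tuples are placed evenly on the machines by any fixed rule.

The hypothesis of Theorem 2 says that $N\ge Cp^{4/\alpha}$. By choosing $C$ large, we can therefore make $\eta p^2$ smaller than any prescribed positive constant. Put
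$$\delta=\tfrac12(2p)^{-1/\tau}\ge\frac1{4p},\qquad \ell=c_1\delta N,$$
where $c_1>0$ is a sufficiently small constant.

**Some machine must use many input tuples.** Let $R$ be good. By (5), every set $A$ with $|A|\le\ell$ has $\Pr[X'_e\in A]\le\delta$.

Call a set $\mathcal O$ of output tuples *narrow* if its projection on every edge has at most $\ell$ elements. For a narrow set, Lemma 4 gives
$$\Pr[X'\in\mathcal O]\le(2\delta)^\tau+O(\eta/\delta)\le\frac1{2p}+O(\eta p)<\frac1p.$$
So $p$ narrow sets cannot cover $\operatorname{Join}(R)$. If an algorithm is correct on $R$, some machine must output a subset of $\operatorname{Join}(R)$ that is not narrow.

**A short view cannot identify that many tuples.** Suppose that all views have at most
$$\beta=\tfrac12\,\ell\log_2(1/\sigma)=\Theta\big(N\log N/p^{1/\tau}\big)$$
bits, and fix the algorithm's coins. There are at most $p2^{\beta+1}$ pairs of a machine and a view. Each pair determines an output set that does not otherwise depend on $R$.

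A fixed set that is not narrow lies in $\operatorname{Join}(R)$ only if more than $\ell$ specified tuples were all sampled. Under the unconditioned distribution, this has probability at most $\sigma^\ell=2^{-2\beta}$. By a union bound,
$$\Pr[R\text{ is good and the algorithm is correct}]\le2p\,2^{-\beta}.$$

Conditioned on goodness, the success probability is at most $4p\,2^{-\beta}$. This is at most $1/10$ for large $C$, since $\beta=\Omega(N/p)$ and $N\ge Cp^2$. Averaging over the coins gives the same bound for randomized algorithms.

**Arbitrary queries.** Now let $H$ be any query, and choose $S$ with $\tau^*(H_S)=\kappa$. The hypergraph $H_S$ has at most $k$ vertices and at most $m$ edges, and none of its edges contains another. Draw $R$ from its hard distribution.

For each $e\in E$, choose an edge $g$ of $H_S$ containing $e\cap S$. Define the relation on $e$ by projecting $R_g$ onto $e\cap S$ and giving every attribute of $e\setminus S$ the value 0.

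These relations have size at most $N$. Every edge of $H_S$ occurs as a trace $e\cap S$, so their join is exactly $\operatorname{Join}(R)$ padded with zeros. The argument above used only that each machine's output is determined by its index, the coins and a short string. It therefore applies to any algorithm for $H$ after deleting the padding, with $\tau=\kappa$. This proves Theorem 2. ∎
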